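\documentclass[11pt, a4paper]{article}
\usepackage[DIV=11]{typearea}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand*{\Re}{\operatorname{Re}}
\renewcommand*{\Im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\aform}{\mathfrak a}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{problem}{Problem}

\title{Sharp dispersive decay for acoustic wave scattering from unbounded rough surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet wave equation above a rough surface of bounded height in $\R^d$. The surface need not be smooth, periodic, small or flat at infinity. We prove that the regularized wave propagator decays from $L^1$ to $L^\infty$ like $t^{-1/2}$ for $d=2$ and like $t^{-1}$ for all $d\ge3$. We first reduce the problem to a strip by the time-domain Dirichlet-to-Neumann operator. This operator is then written in conformal coordinates adapted to the source and the receiver, where its commutator with a suitable space-time weight can be estimated by a convolution inequality. An induction on scales turns this into a weighted bound for the full scattered field. Finally, we construct arbitrarily small smooth surfaces for which $t^{-1}$ cannot be improved. Thus the free decay rate survives arbitrary roughness if and only if $d\le3$.
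\end{abstract}

\section{Introduction}

Waves which propagate above the ground or another extended rough boundary produce echoes at all times, and it is a basic question whether these echoes slow down the decay of the amplitude. In $\R^d$, and above a flat boundary, the amplitude decays like $t^{-(d-1)/2}$. Dispersive estimates of this kind are known for large classes of potentials which decay in all directions (see, e.g., \cite{BS93,DP05} and the survey \cite{Sch21}). Boundaries are more delicate. Outside a ball the free estimate holds for $d=3$ and fails at high frequencies for $d\ge4$ (see \cite{IL17,Iva20}), and inside a convex domain caustics cause a loss (see \cite{ILP14}). For unbounded rough surfaces, most of the theory concerns the time-harmonic problem, which is well-posed at every frequency by \cite{CM05} and in weighted spaces by \cite{CE10}. Time-domain studies of unbounded structures, such as \cite{GLZ17}, give well-posedness and stability bounds rather than decay. We are not aware of an earlier dispersive estimate above a rough surface, even a smooth periodic one.

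In this article we determine the decay rate in every dimension. Let $A$ be the Dirichlet Laplacian in the region $\Omega\subset\R^d$ above a bounded graph. Theorem~\ref{thm:main} states that, for some $N=N(d)$,
\[
 \Bigl\|(1+A)^{-N}\,\frac{\sin(t\sqrt A)}{\sqrt A}\Bigr\|_{L^1(\Omega)\to L^\infty(\Omega)}
 \le C\,(1+|t|)^{-\min\{1,\,(d-1)/2\}},
\]
where $C$ depends only on $d$ and on the height of the surface. In two and three dimensions this is the free rate. Theorem~\ref{thm:sharp} shows that $t^{-1}$ is optimal in all higher dimensions, for every $N$. Unlike the loss outside a ball, this failure of the free rate occurs at a fixed frequency. Our result concerns the rate in time, and we make no attempt to minimize $N$.

The exponent can be guessed from single reflections. At time $t$ a receiver hears a part of the surface of area $t^{d-2}$, and each unit cell contributes an echo of size $t^{-(d-1)}$. The difficulty is multiple scattering. It is not small, and grazing waves carry it over long distances, which corresponds to the square-root singularity of the Dirichlet-to-Neumann symbol on the light cone. For the time-harmonic problem, Chandler-Wilde and Elschner \cite{CE10} treated the commutator of this operator with a slowly varying spatial weight as a small perturbation of the estimate in \cite{CM05}. We use the same principle in space-time. To reach the exact rate, the weight has to follow the wave front of the source and the backward wave front of the receiver simultaneously.

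We choose the weight as a power of the quotient of the two quadratic forms which define these fronts. On the boundary of the strip this quotient depends only on the conformal time of a causal diamond. Since the Dirichlet-to-Neumann operator is a conformally covariant Riesz potential (compare \cite{Rie49,EGV17}), the commutator estimate becomes one-dimensional. The unweighted estimate loses derivatives, so the commutator cannot be absorbed directly. We iterate over a sequence of weights instead.

Section~\ref{Sec2} introduces the scattering problem and section~\ref{Sec3} its variational formulation in a strip. The weighted estimate is proved in section~\ref{Sec4} and the dispersive estimate in section~\ref{Sec5}. Section~\ref{Sec6} shows that the rate is optimal.

\section{Scattering problem}\label{Sec2}

Let $d=n+1\ge2$ and write $X=(x,z)\in\R^n\times\R$. We impose the geometric condition of \cite{CM05}, which requires no regularity of the boundary.

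\begin{assumption}\label{ass}
The set $\Omega\subset\R^d$ is open, and $\{z>h\}\subset\Omega\subset\{z>0\}$ for some $h>0$. If $(x,z)\in\Omega$, then $(x,z+s)\in\Omega$ for all $s>0$.
\end{assumption}

Unless stated otherwise, constants depend only on $d$ and $h$. Let $A$ be the operator $-\Delta$ with form domain $H^1_0(\Omega)$, and put
\[
 E(t):=1_{t>0}\,\frac{\sin(t\sqrt A)}{\sqrt A},\qquad
 K_N(t):=(1+A)^{-N}\,\frac{\sin(t\sqrt A)}{\sqrt A},\qquad
 \sigma:=\min\Bigl\{1,\frac{d-1}2\Bigr\}.
\]
If a source $F$ vanishes for large negative times, the convolution in time $u=E*F$ is the retarded solution of
\[
 \partial_t^2u-\Delta u=F\quad\text{in }\R\times\Omega,\qquad u=0\quad\text{on }\R\times\partial\Omega.
\]
The advanced solution is obtained by reversing time. We use two facts which hold on every open set:
\begin{itemize}
\item The function $E(t)f$ is supported within distance $|t|$ of $\supp f$ (see \cite{Sik04}).
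\item The heat kernel of $A$ is non-negative and bounded by the free one (see \cite{Dav89}). Hence the kernel of $(1+A)^{-m}$ is dominated by that of $(1-\Delta)^{-m}$ on $\R^d$.
\end{itemize}
The free retarded fundamental solution is $E_d=\frac12\pi^{(1-d)/2}\chi_+^{(1-d)/2}(t^2-r^2)$ for $t>0$, where $r=|X|$ and $\chi_+^\mu(s)=s_+^\mu/\Gamma(\mu+1)$ (see \cite[Section~6.2]{Hor90}).

\begin{lemma}\label{lem:free}
Let $\supp\varphi\subset[-1,1]$ and $\|\varphi\|_{C^{d+2}}\le1$. Then $\varphi*E_d$ vanishes for $t<r-1$. If $r\ge1$ or $t\ge4$, then, with $m:=(1+|t-r|)(1+|t|+r)$,
\[
 |\varphi*E_d|\le C\,m^{-(d-1)/2},\qquad |\partial_z(\varphi*E_d)|\le C\,|z|\,m^{-(d+1)/2}.
\]
\end{lemma}
\begin{proof}
Away from the origin, $E_d=c\,(t+r)^{(1-d)/2}\chi_+^{(1-d)/2}(t-r)$. The last factor is a homogeneous distribution of order at most $d$, which is smooth for $t>r$. This gives the first bound. The second follows from $\partial_zE_d=-2\pi z\,E_{d+2}(t,r)$.
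\end{proof}

\section{Reduction to a variational problem in a strip}\label{Sec3}

Put $a:=h+5$, $S:=\Omega\cap\{z<a\}$ and $\Gamma:=\{z=a\}$. Let $V$ be the closure in $H^1(S)$ of the restrictions of functions in $C_c^\infty(\Omega)$. Extension by zero gives $\|u\|_{L^2(S)}\le a\|\partial_zu\|_{L^2(S)}$ for $u\in V$.

For $\Im k>0$ let $b(k,\xi):=(|\xi|^2-k^2)^{1/2}$ be the principal root, so that $\Re b\ge\Im k$, and extend $b$ by continuity to real $k$. Define $P_k\colon V\to V^*$ by the form
\[
 \int_S\bigl(\nabla u\cdot\nabla\overline v-k^2u\overline v\bigr)\dd X
 +\int_{\R^n}b(k,\xi)\,\hat u(\xi)\,\overline{\hat v(\xi)}\dd\xi ,
\]
where $\hat u$ is the unitary Fourier transform of $u|_\Gamma$. For real $k$ and $d\le3$ the next lemma is due to Chandler-Wilde and Monk \cite{CM05}. We need it in all dimensions and for complex $k$, so we give a version of their Rellich argument.

\begin{lemma}\label{lem:apriori}
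For $\Im k\ge0$ the operator $P_k$ is invertible, and $\|P_k^{-1}\|_{V^*\to V}\le C(1+|k|)^3$.
\end{lemma}
\begin{proof}
Let $\Im k>0$. Extension by $\hat u(\xi)e^{-b(z-a)}$ identifies $P_ku=f$ with $(A-k^2)u=f$, so $P_k$ is invertible. We first take $f\in L^2(S)$ and, by conjugation, $\Re k\ge0$. Write $k^2=\kappa+\ii\eta$ and $b=b_1-\ii b_2$. Then $\eta=2b_1b_2\ge0$ and $0\le b_2\le|k|$. Unmarked norms are those of $L^2(S)$. Testing with $u$ and taking imaginary parts gives
\begin{equation}\label{eq:imag}
 \eta\|u\|^2+\int b_2|\hat u|^2\dd\xi\le\|f\|\,\|u\|.
\end{equation}

For $s>0$ the function $u_s(x,z):=(1+s)^{-1/2}u(x,z/(1+s))$ lies in $H^1_0(\Omega)$ by Assumption~\ref{ass}. The Hermitian form $e(u,v):=\int_\Omega(\nabla u\cdot\nabla\overline v-\kappa u\overline v)$ satisfies
\begin{align*}
 2\Re(f+\ii\eta u,u_s-u)_{L^2(\Omega)}&=e(u_s,u_s)-e(u,u)-e(u_s-u,u_s-u)\\
 &\le\bigl((1+s)^{-2}-1\bigr)\|\partial_zu\|^2_{L^2(\Omega)}+|\kappa|\,\|u_s-u\|^2_{L^2(\Omega)}.
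\end{align*}
Since $z\partial_zu\in L^2(\Omega)$, we have $(u_s-u)/s\to-z\partial_zu-u/2$ in $L^2(\Omega)$. Therefore
\[
 \|\partial_zu\|_{L^2(\Omega)}^2\le\Re\,(f+\ii\eta u,\;z\partial_zu+u/2)_{L^2(\Omega)}.
\]
The region $z>a$ contributes $\int\frac{|b|^2}{2b_1}|\hat u|^2$ to the left side and $\int\bigl(ab_2^2+\frac{b_2^2}{2b_1}\bigr)|\hat u|^2$ to the right side. Hence
\[
 \|\partial_zu\|^2\le a|k|\int b_2|\hat u|^2\dd\xi+a\bigl(\eta\|u\|+\|f\|\bigr)\|\partial_zu\|+\tfrac12\|f\|\,\|u\|,
\]
and \eqref{eq:imag} yields $\|u\|\le C(1+|k|)\|f\|$.

The real part of the form gives $\|\nabla u\|^2\le|k|^2\|u\|^2+|\langle P_ku,\overline u\rangle|$ for all $u\in V$. Thus $\|P_k^{-1}\|_{L^2\to V}\le C(1+|k|)^2$. As $P_k^*=P_{-\overline k}$, the same bound holds from $V^*$ to $L^2$. A second use of the real part gives the claim. It extends to real $k$ because $P_k$ is norm continuous for $\Im k\ge0$.
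\end{proof}

We return to the time domain, with the transform $\int e^{\ii kt}u\dd t$. Functions of time are taken real-valued, and $\langle\cdot,\cdot\rangle$ denotes the integral of a product or the corresponding duality. For $p=(t,x)\in\R^{1+n}$ put $Q(p):=t^2-|x|^2$, and let $\CC:=\{t\ge|x|\}$.

The Dirichlet-to-Neumann operator $B\colon H^{1/2}(\R^{1+n})\to H^{-1/2}(\R^{1+n})$ is the Fourier multiplier $b(k,\xi)$. It can be expressed by the Riesz distributions $I_\nu$ (see \cite{Rie49} and \cite[Section~1.2]{BGP07}). These form an entire family of Lorentz invariant distributions supported in $\CC$, with Fourier--Laplace transform $b^{-\nu}$. For $\Re\nu>n+1$,
\begin{equation}\label{eq:riesz}
 I_\nu=c_\nu\,Q^{(\nu-n-1)/2}\,1_\CC,\qquad
 c_\nu=\frac{2^{1-\nu}\pi^{(1-n)/2}}{\Gamma(\frac\nu2)\,\Gamma(\frac{\nu-n+1}2)} .
\end{equation}
In particular, $Bf=I_{-1}*f$ is supported in $\supp f+\CC$.

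\begin{problem}\label{prob}
Given $F\in H^4(\R;V^*)$, find $u\in H^1(\R;V)$ such that
\[
 \aform(u,\phi):=\int_\R\int_S\bigl(\nabla u\cdot\nabla\phi-\partial_tu\,\partial_t\phi\bigr)\dd X\dd t
 +\langle B(u|_\Gamma),\phi|_\Gamma\rangle=\langle F,\phi\rangle
\]
for all $\phi\in H^1(\R;V)$.
\end{problem}

By Lemma~\ref{lem:apriori} and Plancherel's theorem, Problem~\ref{prob} has a unique solution, and
\begin{equation}\label{eq:unweighted}
 \|u\|_{H^j(\R;V)}\le C\|F\|_{H^{j+3}(\R;V^*)},\qquad j\ge0 .
\end{equation}
If $F\in H^4(\R;L^2(S))$ vanishes for large negative $t$, then $u=(E*F)|_S$. Indeed, $e^{-ct}(E*F)|_S$ is given by the multiplier $P_{k+\ii c}^{-1}$ applied to $e^{-ct}F$, and we may let $c\downarrow0$. By time reversal, the advanced solution $\phi$ with source $g$ satisfies \eqref{eq:unweighted} and $\aform(v,\phi)=\langle g,v\rangle$ for all $v\in H^1(\R;V)$.

\section{Weighted estimates for the strip problem}\label{Sec4}

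Fix $T\ge0$, $y_1,y_2\in\R^n$ and $H_1,H_2\ge1$. No constant in this section depends on these parameters. Put
\[
 R_i(x):=\sqrt{|x-y_i|^2+H_i^2},\qquad \rho_1:=t-R_1,\qquad \rho_2:=T-t-R_2 ,
\]
and define the bounded sets $D_s:=\{\rho_1>-s,\ \rho_2>-s\}\subset\R^{1+n}$. The sets $\{\rho_1\ge c\}$ and $\{\rho_2\le c\}$ are invariant under addition of $\CC$, and $\{\rho_2\ge c\}$ is invariant under addition of $-\CC$. For $L\ge4$ we define on $D_L$
\[
 q_{1,L}:=(t+L)^2-R_1^2,\qquad q_{2,L}:=(T+L-t)^2-R_2^2,\qquad
 w_L:=\Bigl(\frac{q_{1,L}}{q_{2,L}}\Bigr)^{5/8},\qquad w:=w_4 .
\]
The factorization $q_{i,L}=(\rho_i+L)(\rho_i+2R_i+L)$ shows that
\begin{equation}\label{eq:weights}
\begin{aligned}
 &|\partial^\beta w_L|\le C_\beta L^{-|\beta|}w_L\quad\text{on }D_{3L/4},\qquad
 C^{-1}w_{4L}\le w_L\le Cw_{4L}\quad\text{on }D_{L/2},\\
 &L^{-2}w\le w_L\le L^2w\quad\text{on }\overline{D_2}.
\end{aligned}
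\end{equation}
Cut-off functions between two sets $D_{cL}$ and $D_{c'L}$ are taken of the form $\chi(\rho_1/L)\chi(\rho_2/L)$. Their derivatives of any positive order are $O(1/L)$.

For functions on $\R\times S$, a support condition in $\R^{1+n}$ refers to the variables $(t,x)$, and $\|\cdot\|_D$ is the $L^2$ norm over $\{(t,x)\in D,\ (x,z)\in S\}$. The aim of this section is the following theorem.

\begin{theorem}\label{thm:weighted}
Let $F_1\in H^{45}_{\mathrm{loc}}(\R;L^2(S))$ and $F_2\in L^2_{\mathrm{loc}}(\R;L^2(S))$ be supported in $\{\rho_1\ge0\}$ and $\{\rho_2\ge0\}$, respectively. Then
\[
 |\langle E*F_1,F_2\rangle|\le C\sum_{j=0}^{45}\|w\,\partial_t^jF_1\|_{D_1}\;\|w^{-1}F_2\|_{D_1}.
\]
\end{theorem}

\subsection{Alternative formulation in conformal coordinates}

Suppose that $D_L$ is not empty, and put $p_1:=(-L,y_1)$, $p_2:=(T+L,y_2)$. Then $q_{i,L}(p)=Q(p-p_i)-H_i^2$. The set $D_L$ consists of the points for which $p-p_1$ and $p_2-p$ are future timelike with lengths greater than $H_1$ and $H_2$. Hence $\ell:=Q(p_2-p_1)^{1/2}>H_1+H_2$. The numbers
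\[
 s_1:=\frac{\ell^2+H_1^2-H_2^2}{2\ell},\qquad s_2:=\ell-s_1
\]
satisfy $s_i>H_i$ and $s_1^2-H_1^2=s_2^2-H_2^2=:r^2$ with $r>0$. After a translation and an orthochronous Lorentz transformation we have coordinates $(\tilde t,\tilde x)$ in which $p_1=(-s_1,0)$ and $p_2=(s_2,0)$. Then
\[
 q_{1,L}=\tilde t^{\,2}-|\tilde x|^2+2s_1\tilde t+r^2,\qquad
 q_{2,L}=\tilde t^{\,2}-|\tilde x|^2-2s_2\tilde t+r^2 .
\]
Since $s_i-H_i\le r\le s_i$, the set $D_L$ lies in the diamond $\{|\tilde t|+|\tilde x|<r\}$.

We use the standard conformal parametrization of this diamond by $\R\times\HH^n$ (see, e.g., \cite{CHM11}). With $\HH^n=\{Z=(Z_0,\underline Z):Z_0=\sqrt{1+|\underline Z|^2}\}$ it reads
\[
 \tilde t=\omega\sinh\tau,\qquad \tilde x=\omega\underline Z,\qquad \omega:=\frac r{\cosh\tau+Z_0}.
\]
From $r^2+\tilde t^{\,2}-|\tilde x|^2=2r\omega\cosh\tau$ and $r^2-\tilde t^{\,2}+|\tilde x|^2=2r\omega Z_0$ one obtains
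\begin{equation}\label{eq:conformal}
 Q(p-p')=2\omega\omega'\bigl(\cosh(\tau-\tau')-\cosh\dist(Z,Z')\bigr),
\end{equation}
where primes denote values at the second point. The Minkowski metric becomes $\omega^2(\mathrm d\tau^2-g_{\HH^n})$, the field $\partial_\tau$ is future directed, and $\mathrm dp=\omega^{n+1}\dd\tau\dd Z$.

\begin{lemma}\label{lem:geometry}
On $D_L$ we have $w_L=c\,e^{5s(\tau)/4}$, where $c>0$ is constant and the function $s(\tau)$, defined on an interval, satisfies
\begin{equation}\label{eq:moebius}
 \theta:=\frac{\mathrm ds}{\mathrm d\tau}\ge1,\qquad \sinh(s-s')=\sqrt{\theta\theta'}\,\sinh(\tau-\tau').
\end{equation}
On $D_{3L/4}$ we have, for every smooth $f$,
\begin{equation}\label{eq:small}
 \frac\theta\omega\le\frac8L,\qquad\frac\theta{\omega^2}\le\frac{64}{L^2},\qquad
 \frac\theta{\omega^2}|\nabla_Zf|\le\frac CL|\nabla_{t,x}f|,\qquad|\nabla_Z\omega|\le\omega .
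\end{equation}
\end{lemma}
\begin{proof}
Define $\tau_i>0$ by $\sinh\tau_i=r/H_i$, so that $\cosh\tau_i=s_i/H_i$. Then $q_{1,L}=2\omega H_1\sinh(\tau+\tau_1)$ and $q_{2,L}=2\omega H_2\sinh(\tau_2-\tau)$. We set
\[
 e^{2s}:=\frac{\sinh(\tau+\tau_1)}{\sinh(\tau_2-\tau)},\qquad-\tau_1<\tau<\tau_2 .
\]
Then $2\theta=\coth(\tau+\tau_1)+\coth(\tau_2-\tau)\ge2$. Moreover, $e^{2s}$ is a M\"obius function of $e^{2\tau}$, which gives the identity in \eqref{eq:moebius}.

The Minkowski gradient of $s$ is the future timelike vector $\theta\omega^{-2}\partial_\tau$, of length $\theta/\omega$. In the original coordinates its time component is
\[
 \partial_ts=\frac{t+L}{q_{1,L}}+\frac{T+L-t}{q_{2,L}}\le\frac8L\qquad\text{on }D_{3L/4}.
\]
This gives the first bound in \eqref{eq:small}, and the second follows from $\theta\ge1$. If $e$ is a unit tangent vector of $\HH^n$, then $\theta\omega^{-2}(\partial_\tau\pm e)$ are future null vectors whose time components add up to at most $16/L$. Hence $\theta\omega^{-2}e$ has Euclidean length at most $C/L$, which is the third bound. The last follows from $|\nabla_ZZ_0|\le Z_0$.
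\end{proof}

Let $\Lambda:=(-\Delta_{\HH^n}-(n-1)^2/4)^{1/2}$, and let $(\cdot,\cdot)$ be the scalar product of $L^2(\HH^n)$.

\begin{lemma}\label{lem:kernel}
Let $f,g\in C_c^\infty(D_L)$, and put $\mathsf f:=\omega^{n/2}f$, $\mathsf g:=\omega^{n/2}g$. Then
\[
 \langle Bf,g\rangle=\int(\partial_\tau\mathsf f,\mathsf g)\dd\tau
 +\iint_{\tau>\tau'}\bigl(\kappa(\tau-\tau',\Lambda)\mathsf f(\tau'),\mathsf g(\tau)\bigr)\dd\tau'\dd\tau ,
\]
where $\kappa(\tau,\lambda)$ is bounded on bounded sets and
\begin{equation}\label{eq:kappa}
 |\kappa(\tau,\lambda)|\le C(1+\lambda)^{1/2}(1+\tau)^{3/2}(\sinh\tau)^{-3/2},\qquad\tau>0,\ \lambda\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
We use the Selberg transform (see \cite[Chapter~XI]{Cha84}). If $K$ is continuous with compact support, the operator on $L^2(\HH^n)$ with kernel $K(2\cosh\dist(Z,Z'))$ is the function of $\Lambda$ given by
\[
 \lambda\mapsto\int_\R\cos(\lambda\varrho)\int_{\R^{n-1}}K(2\cosh\varrho+|\eta|^2)\dd\eta\dd\varrho .
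\]
For $n=1$ the inner integral is absent. Let $\Re\nu>n+1$, and put $\mathsf f_\nu:=\omega^{(\nu+n+1)/2}f$ and $\mathsf g_\nu:=\omega^{(\nu+n+1)/2}g$. By \eqref{eq:riesz} and \eqref{eq:conformal},
\begin{equation}\label{eq:Inu}
 \langle I_\nu*f,g\rangle=\iint_{\tau>\tau'}\bigl(\kappa_\nu(\tau-\tau',\Lambda)\mathsf f_\nu(\tau'),\mathsf g_\nu(\tau)\bigr)\dd\tau'\dd\tau ,
\end{equation}
where $\kappa_\nu(\tau,\cdot)$ is the transform of $K(y)=c_\nu(2\cosh\tau-y)_+^{(\nu-n-1)/2}$. Evaluating the $\eta$-integral and substituting $\varrho=\tau(2\alpha-1)$, we find
\begin{align*}
 \kappa_\nu(\tau,\lambda)&=\frac{2^{1-\nu}}{\Gamma(\nu/2)^2}\int_{-\tau}^\tau\cos(\lambda\varrho)(2\cosh\tau-2\cosh\varrho)^{\nu/2-1}\dd\varrho\\
 &=\frac{\tau^{\nu-1}}{\Gamma(\nu)}\Phi_\nu(0)
 +\frac{\tau^{\nu-1}}{\Gamma(\nu/2)^2}\int_0^1\bigl(\alpha(1-\alpha)\bigr)^{\nu/2-1}\bigl(\Phi_\nu(\alpha)-\Phi_\nu(0)\bigr)\dd\alpha ,
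\end{align*}
with
\[
 \Phi_\nu(\alpha):=\cos\bigl(\lambda\tau(2\alpha-1)\bigr)\bigl[m(\tau\alpha)\,m(\tau-\tau\alpha)\bigr]^{\nu/2-1},\qquad m(y):=\frac{\sinh y}y .
\]

Since $\Phi_\nu(0)=\Phi_\nu(1)$, we have $\Phi_\nu(\alpha)-\Phi_\nu(0)=O\bigl((1+\lambda^2)\tau^2\alpha(1-\alpha)\bigr)$ for bounded $\tau$. Thus the second term of $\kappa_\nu$ continues holomorphically to $\Re\nu>-2$ as a locally integrable function of $\tau$, with polynomial bounds in $\lambda$. The first term is an entire family of distributions in $\tau$. At $\nu=-1$ it is the derivative of the Dirac mass, because $\Phi_\nu(0)=1+O(\tau^2)$. The functions $\mathsf f_\nu,\mathsf g_\nu$ are entire in $\nu$ with values in $C_c^\infty(\R\times\HH^n)$. We may therefore continue \eqref{eq:Inu} to $\nu=-1$, and we obtain the stated formula with
\[
 \kappa(\tau,\lambda)=\frac1{4\pi\tau^2}\int_0^1\bigl(\alpha(1-\alpha)\bigr)^{-3/2}\bigl(\Phi_{-1}(\alpha)-\Phi_{-1}(0)\bigr)\dd\alpha .
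\]
From $m(y)\ge ce^y/(1+y)$ and $|m'|\le m$ we get
\[
 |\Phi_{-1}(\alpha)-\Phi_{-1}(0)|\le C(1+\tau)^3e^{-3\tau/2}\min\bigl\{1,(1+\lambda)\tau\alpha(1-\alpha)\bigr\}.
\]
The integral of the minimum against $(\alpha(1-\alpha))^{-3/2}$ is at most $C((1+\lambda)\tau)^{1/2}$. This proves \eqref{eq:kappa}.
\end{proof}

\subsection{Commutator estimate for the Dirichlet-to-Neumann operator}

\begin{proposition}\label{prop:comm}
If $f,g\in H^{1/2}(\R^{1+n})$ have compact support in $D_{L/2}$, then
\[
 \bigl|\langle Bf,g\rangle-\langle B(w_L^{-1}f),w_Lg\rangle\bigr|\le CL^{-1/2}\|f\|_{H^{1/4}}\|g\|_{H^{1/4}} .
\]
\end{proposition}
\begin{proof}
By mollification we may assume that $f$ and $g$ are smooth. We apply Lemma~\ref{lem:kernel} to both terms. The local parts differ by $\frac54\int\theta\omega^{-1}fg\dd p$, which is at most $CL^{-1}\|f\|_{L^2}\|g\|_{L^2}$ by \eqref{eq:small}.

In the double integrals the kernels differ by $\kappa(\tau-\tau',\Lambda)\bigl(1-e^{5(s-s')/4}\bigr)$. Put $\langle\Lambda\rangle:=(1+\Lambda^2)^{1/2}$ and $n_f(\tau):=\|\langle\Lambda\rangle^{1/4}\mathsf f(\tau)\|_{L^2(\HH^n)}$, and define $n_g$ in the same way. We use \eqref{eq:kappa}, \eqref{eq:moebius}, $\tau-\tau'\le s-s'$ and $\mathrm d\tau=\mathrm ds/\theta$. The difference of the double integrals is then bounded by
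\[
 C\iint_{s>s'}J(s-s')\,(\theta^{-1/4}n_f)(s')\,(\theta^{-1/4}n_g)(s)\dd s'\dd s,\qquad
 J(y):=\frac{(1+y)^{3/2}(e^{5y/4}-1)}{(\sinh y)^{3/2}} .
\]
The function $J$ is integrable on $(0,\infty)$, since $5/4<3/2$. By Young's inequality it suffices to show
\begin{equation}\label{eq:interp}
 \Bigl(\int\theta^{1/2}n_f^2\dd\tau\Bigr)^{1/2}\le CL^{-1/4}\|f\|_{H^{1/4}} .
\end{equation}

Let $\chi$ equal $1$ on $D_{L/2}$ and have support in $D_{3L/4}$. For $0\le\Re\zeta\le1$ define
\[
 U_\zeta f:=\langle\Lambda\rangle^\zeta\bigl[(\theta\omega^{-2})^\zeta\,\omega^{(n+1)/2}\chi f\bigr]\in L^2(\R\times\HH^n).
\]
For $\Re\zeta=0$ we have $\|U_\zeta f\|\le\|f\|_{L^2}$. For $\Re\zeta=1$ we use $\langle\Lambda\rangle^2\le1-\Delta_{\HH^n}$, the bounds \eqref{eq:small}, and the fact that $\theta$ does not depend on $Z$. They give $\|U_\zeta f\|\le C(1+|\zeta|)L^{-1}\|f\|_{H^1}$. Stein's interpolation theorem \cite{Ste56} yields $\|U_{1/4}f\|\le CL^{-1/4}\|f\|_{H^{1/4}}$, which is \eqref{eq:interp}.
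\end{proof}

\subsection{Induction on the scale of the weight}

Put $\mathcal N_L(u):=\|w_Lu\|_{D_{L/8}}+\|w_L\nabla u\|_{D_{L/8}}$.

\begin{lemma}\label{lem:step}
Let $F\in C_c^\infty(\R;L^2(S))$ be supported in $\{\rho_1\ge0\}$, and let $u=(E*F)|_S$. For $L\ge4$,
\[
 \mathcal N_L(u)\le C\sum_{j=0}^4\|w_L\partial_t^jF\|_{D_{L/2}}+CL^{-1/2}\sum_{j=0}^5\mathcal N_{4L}(\partial_t^ju).
\]
\end{lemma}
\begin{proof}
(i) Let $g\in C_c^\infty(\R;L^2(S))$ be supported in $D_{L/4}$, and let $\phi$ be the advanced solution with source $g$. Then $\|\phi\|_{H^1(\R;V)}\le C\|g\|_{H^4(\R;V^*)}$. By finite propagation speed, $u$ is supported in $\{\rho_1\ge0\}$ and $\phi$ in $\{\rho_2\ge-L/4\}$. Let $\tilde\chi$ equal $1$ on $D_{L/3}$ and have compact support in $D_{L/2}$, and put $\tilde w:=\tilde\chi w_L$. Then
\[
 \langle w_Lu,g\rangle=\aform(\tilde wu,\phi)=\langle F,\tilde w\phi\rangle+\bigl[\aform(\tilde wu,\phi)-\aform(u,\tilde w\phi)\bigr].
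\]
The volume part of the bracket is
\[
 \int_\R\int_S\nabla\tilde w\cdot(u\nabla\phi-\phi\nabla u)-\partial_t\tilde w\,(u\partial_t\phi-\phi\partial_tu)\dd X\dd t ,
\]
and $|\nabla_{t,x}\tilde w|\le Cw_L/L$. The boundary part, with traces on $\Gamma$ understood, is
\[
 \langle B(\tilde wu),\phi\rangle-\langle Bu,\tilde w\phi\rangle
 =\langle B(\tilde wu),\tilde\chi\phi\rangle-\langle B(\tilde\chi u),\tilde w\phi\rangle .
\]
To see this equality, note that $B(\tilde wu)$ is supported in $\{\rho_1\ge0\}$ while $(1-\tilde\chi)\phi$ is supported in $\{\rho_1\le-L/3\}$. Likewise, $(1-\tilde\chi)u$ and $B((1-\tilde\chi)u)$ are supported in $\{\rho_2\le-L/3\}$, which does not meet $\supp\phi$.

We apply Proposition~\ref{prop:comm} to the traces of $\tilde wu$ and $\tilde\chi\phi$. With the trace theorem on $\R^{1+n}\times(h,a)$ and \eqref{eq:weights}, we arrive at
\begin{equation}\label{eq:dual}
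 |\langle w_Lu,g\rangle|\le C\Bigl(\|w_LF\|_{D_{L/2}}+L^{-1/2}\bigl(\mathcal N_{4L}(u)+\mathcal N_{4L}(\partial_tu)\bigr)\Bigr)\|g\|_{H^4(\R;V^*)} .
\end{equation}

(ii) Let $\chi$ equal $1$ on $D_{L/8}$ and have compact support in $D_{L/4}$, and put $U:=\chi w_Lu$. By \eqref{eq:weights},
\[
 \mathcal N_L(u)\le C\|U\|_{L^2(\R;V)},\qquad(1-\partial_t^2)^2U=\sum_{j=0}^4\chi_j\,w_L\partial_t^ju ,
\]
where the functions $\chi_j(t,x)$ are supported in $D_{L/4}$ and have uniformly bounded derivatives of each order. The norm $\|U\|_{L^2(\R;V)}$ is comparable to the supremum of $|\langle(1-\partial_t^2)^2U,g\rangle|$ over $g\in C_c^\infty(\R;L^2(S))$ with $\|g\|_{H^4(\R;V^*)}\le1$. The claim follows from \eqref{eq:dual}, applied to $\partial_t^ju$ and $\chi_jg$.
\end{proof}

Each application of Lemma~\ref{lem:step} costs five derivatives. Since $L$ grows geometrically, the accumulated gain beats the growth of the derivatives of a Gevrey function. Such functions can have compact support, so causality is preserved.

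\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $\chi=1$ on $[-\frac12,\infty)$ and $\chi=0$ near $(-\infty,-1]$, and put $F:=\chi(\rho_2)F_1$. By finite propagation speed, replacing $F_1$ by $F$ does not change $\langle E*F_1,F_2\rangle$. With $\|F\|_*:=\sum_{j\le45}\|w\partial_t^jF\|_{D_1}$, it suffices to prove $\|w(E*F)\|_{D_0}\le C\|F\|_*$.

Choose $\psi\in C_c^\infty((0,1))$ with $\int\psi=1$, $\int t^j\psi=0$ for $1\le j\le44$, and $\|\psi^{(j)}\|_\infty\le C^{j+1}(j!)^2$. A Gevrey bump function times a suitable polynomial has these properties. Write $\psi_\lambda:=\lambda\psi(\lambda\,\cdot)$. Then $\psi-\psi_{1/2}=\Psi^{(45)}$ for some $\Psi$ supported in $[0,2]$ which obeys derivative bounds of the same form. We decompose $F=\sum_{\lambda=1,2,4,\dots}F^\lambda$ with
\[
 F^1:=\psi*F,\qquad F^\lambda:=(\psi_\lambda-\psi_{\lambda/2})*F=\lambda^{-45}\,\Psi_\lambda*\partial_t^{45}F\quad(\lambda\ge2).
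\]
Each $F^\lambda$ is supported in $\{\rho_1\ge0\}\cap\overline{D_2}$, and \eqref{eq:weights} gives
\begin{equation}\label{eq:gevrey}
 \|w_L\partial_t^jF^\lambda\|_{D_{L/2}}\le L^2C^{j+1}(j!)^2\lambda^{j-45}\|F\|_*,\qquad j\ge0,\ L\ge4 .
\end{equation}

Fix $\lambda$, and put $u:=(E*F^\lambda)|_S$, $L_m:=4^{m+1}\lambda^{10}$ and $M_m:=\max_{j\le5m}\mathcal N_{L_m}(\partial_t^ju)$. Lemma~\ref{lem:step}, applied to the time derivatives of $u$, gives
\[
 M_m\le C^{m+1}\bigl((5m+4)!\bigr)^2\lambda^{5m-21}\|F\|_*+C_0\,2^{-m}\lambda^{-5}M_{m+1},
\]
where we used $L_m^2=16^{m+1}\lambda^{20}$. We iterate this inequality $m$ times. The remainder is $C_0^m2^{-m(m-1)/2}\lambda^{-5m}M_m$. The weight $w_L$ is bounded on $D_{L/8}$ by a constant depending on $T$ but not on $L$. Thus \eqref{eq:unweighted} yields $M_m\le\tilde C^{m+1}((5m+3)!)^2$, with $\tilde C$ depending on $F$, $\lambda$ and the geometry but not on $m$. Hence the remainder tends to zero, and
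\[
 M_0\le\lambda^{-21}\|F\|_*\sum_{m\ge0}C^{m+1}\bigl((5m+4)!\bigr)^2\,2^{-m(m-1)/2}\le C\lambda^{-21}\|F\|_* .
\]
By \eqref{eq:weights}, $\|wu\|_{D_0}\le L_0^2M_0\le C\lambda^{-1}\|F\|_*$. Summation over dyadic $\lambda$ completes the proof.
\end{proof}

\section{Dispersive estimate for the rough surface}\label{Sec5}

We can now prove our main result. Recall that $\sigma=\frac12$ for $d=2$ and $\sigma=1$ for $d\ge3$.

\begin{theorem}\label{thm:main}
There is an integer $N=N(d)$ such that, for every $\Omega$ satisfying Assumption~\ref{ass} and all $t\in\R$,
\[
 \|K_N(t)\|_{L^1(\Omega)\to L^\infty(\Omega)}+\|\partial_tK_N(t)\|_{L^1(\Omega)\to L^\infty(\Omega)}\le C(d,h)\,(1+|t|)^{-\sigma}.
\]
\end{theorem}

We will apply Theorem~\ref{thm:weighted} to the fields which the source and the receiver induce in the strip. The next lemma bounds their weighted norms. We write $q_i:=q_{i,4}$ and $\mu:=\frac54-\sigma$.

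\begin{lemma}\label{lem:integrals}
For all $T\ge0$, $y_i\in\R^n$ and $H_i\ge1$,
\[
 H_1^2\int_{D_1}q_1^{-n-2}w^2\dd p\le\frac{C\,(H_1/H_2)^\mu}{(1+T)^\sigma},\qquad
 H_2^2\int_{D_1}q_2^{-n-2}w^{-2}\dd p\le\frac{C\,(H_2/H_1)^\mu}{(1+T)^\sigma}.
\]
\end{lemma}
\begin{proof}
By symmetry it suffices to treat the first integrand, which is $q_1^{-n-3/4}q_2^{-5/4}$. We use the variables $\xi:=x-y_1$ and $v:=\rho_1+4$, and put $T_v:=T+8-v$. On $D_1$ we have
\[
 v>3,\qquad T_v>|y_2-y_1|+3,\qquad q_1\ge vR_1,\qquad q_2\ge H_2 .
\]
For fixed $v$,
\[
 q_2=(T_v-R_1)^2-R_2^2=c(v)-2T_v\,\psi(\xi),\qquad\psi(\xi):=R_1-e\cdot\xi,\quad e:=\frac{y_2-y_1}{T_v},
\]
where $|e|<1$ and $c(v)$ does not depend on $\xi$. We claim that
\begin{equation}\label{eq:slice}
 H_1^2\int_{q_2\ge H_2}R_1^{-n-3/4}q_2^{-5/4}\dd\xi\le C\,(H_1/H_2)^\mu\,T_v^{-\sigma}.
\end{equation}
This proves the lemma, because $\int_3^{T+5}v^{-n-3/4}T_v^{-\sigma}\dd v\le C(1+T)^{-\sigma}$.

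(i) Let $n\ge2$. We first show that, for $R=\sqrt{|\xi|^2+H^2}$ on $\R^2$ and $G\ge0$,
\begin{equation}\label{eq:plane}
 \int_{\R^2}R^{-2}\,G(R-e\cdot\xi)\dd\xi\le\frac{2\pi}H\int_\R G .
\end{equation}
Apply the Lorentz boost with velocity $e$ to $(R,\xi)$, and put $\gamma:=(1-|e|^2)^{-1/2}$. The new variables satisfy $\tilde R=\gamma(R-e\cdot\xi)$ and $R=\gamma(\tilde R+e\cdot\tilde\xi)$. Moreover, $\mathrm d\xi/R=\mathrm d\tilde\xi/\tilde R=\mathrm d\tilde R\dd\vartheta$, where $\vartheta$ is the polar angle of $\tilde\xi$. Now \eqref{eq:plane} follows from
\[
 \int_0^{2\pi}\frac{\mathrm d\vartheta}{R}=\frac{2\pi}{\gamma\sqrt{\tilde R^2-|e|^2|\tilde\xi|^2}}\le\frac{2\pi}{\gamma H}.
\]
In general, we split $\xi=(\xi',\xi'')\in\R^2\times\R^{n-2}$ with $e$ in the first factor, and put $H^2:=H_1^2+|\xi''|^2$. Then $R_1^{-n-3/4}\le R_1^{-2}H^{-n+5/4}$, and \eqref{eq:plane} gives
\[
 \int_{\R^n}R_1^{-n-3/4}G(\psi)\dd\xi\le C\int_{\R^{n-2}}H^{-n+1/4}\dd\xi''\int_\R G\le CH_1^{-7/4}\int_\R G .
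\]
For $G(\psi)=q_2^{-5/4}1_{q_2\ge H_2}$ we have $\int G=2H_2^{-1/4}/T_v$. This is \eqref{eq:slice}.

(ii) Let $n=1$. On the interval $\{R_1\le R\}$ we have $\psi''\ge H_1^2/R^3$. Hence, for an interval $I$, the part of it on which $\psi\in I$ has length at most $C|I|^{1/2}R^{3/2}/H_1$. Summing over $R=2^iH_1$, $i\ge1$, we obtain
\[
 \int_{\psi\in I}R_1^{-7/4}\dd\xi\le CH_1^{-5/4}|I|^{1/2}.
\]
The condition $2^jH_2\le q_2<2^{j+1}H_2$ corresponds to $|I|=2^jH_2/(2T_v)$. Summation over $j\ge0$ bounds the left side of \eqref{eq:slice} by $C(H_1/H_2)^{3/4}T_v^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:local}
For $i=1,2$ let $f_i\in L^2(\Omega)$ be supported in a unit ball with arbitrary centre $(y_i,z_i)$, with $\|f_i\|_{L^2}\le1$. Let $\supp\varphi_i\subset[-1,1]$ and $\|\varphi_i\|_{C^{d+47}}\le1$. Then, for all $t_0\in\R$,
\[
 \bigl|\langle E*(\varphi_1f_1),\varphi_2(\cdot-t_0)f_2\rangle\bigr|\le C(1+|t_0|)^{-\sigma}.
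\]
\end{lemma}
\begin{proof}
For $t_0\le5$ this follows from $\|E(t)\|\le\max\{t,0\}$. Let $t_0>5$, and put $c:=h+3$ and $T:=t_0+2c$. After a shift in time the two sources are $g_1:=\varphi_1(t-c)f_1$ and $g_2:=\varphi_2(t-T+c)f_2$. Put $H_i:=1$ if $z_i\le h+4$, and $H_i:=z_i$ otherwise. We construct a function $v_1$ and a source $F_1$ in the strip, supported in $\{\rho_1\ge0\}$, such that $E*g_1=v_1+E*F_1$ and
\begin{equation}\label{eq:F1}
 \sum_{j\le45}\|w\partial_t^jF_1\|_{D_1}^2\le C(H_1/H_2)^\mu(1+T)^{-\sigma}.
\end{equation}

(i) If $z_1\le h+4$, take $v_1:=0$ and $F_1:=g_1$. On $D_1\cap\supp g_1$ we have $q_1\le C$ and $q_2\ge T+4-t+R_2\ge C^{-1}(1+T+H_2)$. Hence $w^2\le CH_2^{-\mu}(1+T)^{-\sigma}$ there, which gives \eqref{eq:F1}.

(ii) If $z_1>h+4$, let $v^0$ be the free retarded solution with source $g_1$, and put $v(t,x,z):=v^0(t,x,z)-v^0(t,x,-z)$. Let $\chi(z)=0$ for $z\le h$ and $\chi(z)=1$ for $z\ge h+1$. We take
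\[
 v_1:=\chi v,\qquad F_1:=2\chi'\partial_zv+\chi''v .
\]
For $|z|\le h+1$, the distance from $(x,z)$ to any point of $\supp f_1$ is at least $1$ and differs from $R_1(x)$ by at most $h+2$. We apply Lemma~\ref{lem:free} to $\partial_zv^0$ and use $v=\int_{-z}^z\partial_zv^0$. For $0\le z\le h+1$ it follows that $v$ is supported in $\{\rho_1\ge0\}$ and that
\begin{equation}\label{eq:incident}
 |\partial_t^jv|+|\partial_t^j\partial_zv|\le CH_1\,q_1^{-(n+2)/2},\qquad j\le45 .
\end{equation}
Now \eqref{eq:F1} follows from Lemma~\ref{lem:integrals}.

(iii) In the same way, the advanced solution with source $g_2$ is the sum of a function $v_2$ and the advanced solution with a source $F_2$. This source is supported in $\{\rho_2\ge0\}$, and
\[
 \|w^{-1}F_2\|_{D_1}^2\le C(H_2/H_1)^\mu(1+T)^{-\sigma}.
\]
Consequently,
\[
 \langle E*g_1,g_2\rangle=\langle v_1,g_2\rangle+\langle F_1,v_2\rangle+\langle E*F_1,F_2\rangle .
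\]
By Theorem~\ref{thm:weighted} the last term is $O((1+T)^{-\sigma})$, since the powers of $H_1/H_2$ cancel. The first term is $O(t_0^{-(d-1)/2})$ by Lemma~\ref{lem:free}, and so is the second in case (i). In case (ii), $F_1$ is supported in $h\le z\le h+1$, where $v_2$ obeys the analogue of \eqref{eq:incident}. The Cauchy--Schwarz inequality with weight $w$ and Lemma~\ref{lem:integrals} then bound the second term by $C(1+T)^{-\sigma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $l$ with $2l-2\ge d+48$, and let $\psi$ be the even function with Fourier transform $(1+k^2)^{-l}$. Its derivatives up to order $2l-2$ are continuous and $O(e^{-|t|/2})$. By a partition of unity, $\psi=\sum_{j\in\mathbb Z}\varphi_j(\cdot-j)$ with $\supp\varphi_j\subset[-1,1]$ and $\|\varphi_j\|_{C^{d+48}}\le Ce^{-|j|/2}$. The spectral theorem gives
\[
 K_{2l}=\psi*\psi*\bigl(E-E(-\,\cdot)\bigr).
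\]
We cover $\R^d$ by a grid of cubes of diameter $1$. Summing Lemma~\ref{lem:local} over the pieces of $\psi$, we obtain for any two cubes $W,W'$
\[
 \|1_{W'}K_{2l}(t)1_W\|_{L^2\to L^2}\le C(1+|t|)^{-\sigma}.
\]
The same holds for $\partial_tK_{2l}$, with $\psi'$ in place of one factor $\psi$.

For an integer $m>d/4$, the kernel of $(1-\Delta)^{-m}$ is square integrable and decays exponentially. By domination,
\[
 \sum_W\|1_W(1+A)^{-m}f\|_{L^2}\le C\|f\|_{L^1}.
\]
With $N:=2l+2m$, we conclude that $|\langle K_N(t)f,g\rangle|\le C(1+|t|)^{-\sigma}\|f\|_{L^1}\|g\|_{L^1}$, and likewise for $\partial_tK_N$.
\end{proof}

\section{Optimality of the decay rate}\label{Sec6}

For $d=2,3$ the rate in Theorem~\ref{thm:main} is optimal for every $\Omega$, because a source placed high enough produces the free wave up to any prescribed time. For $d\ge4$ we use a sequence of Fresnel zone plates. A perturbation which oscillates with the sum of the distances to the source and the receiver also underlies the counterexample of Goldberg and Visan \cite{GV06} for Schr\"odinger operators with potentials of low regularity.

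\begin{theorem}\label{thm:sharp}
Let $d\ge4$. There are $\varepsilon_0>0$ and a smooth function $\eta\colon\R^n\to[0,1]$ with bounded derivatives of all orders such that the following holds. For $0<\varepsilon<\varepsilon_0$, the domain $\Omega_\varepsilon:=\{z>\varepsilon\eta(x)\}$ satisfies
\[
 \limsup_{t\to\infty}\;t\,\|K_N(t)\|_{L^1(\Omega_\varepsilon)\to L^\infty(\Omega_\varepsilon)}>0\qquad\text{for every }N\in\mathbb N .
\]
\end{theorem}
\begin{proof}
(i) Construction. For $H\ge10$ put
\[
 R_1:=\sqrt{|x|^2+H^2},\qquad R_2:=\sqrt{|x|^2+4H^2},\qquad\Theta_H:=R_1+R_2 .
\]
Let $0\le\vartheta\le1$ be smooth, non-zero and supported in $\{1<|x|<2\}$. We define
\[
 \eta(x):=\sum_{j\ge1}\vartheta(x/H^{(j)})\,\frac{1+\cos\Theta_{H^{(j)}}(x)}2,\qquad H^{(j)}:=10^{j^2}.
\]
The terms have disjoint supports, and every derivative of $\eta$ is bounded. Let $f\ge0$ be a non-zero smooth radial function supported in the unit ball, and let $f_1$ and $f_2$ be its translates to $(0,H)$ and $(0,2H)$. With $k:=1+\ii/H$ and $A$ the Dirichlet Laplacian of $\Omega_\varepsilon$, put
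\[
 m_\varepsilon(H):=\int f_2\,(A-k^2)^{-1}f_1\dd X=\int_{H-2}^\infty e^{\ii kt}\langle E(t)f_1,f_2\rangle\dd t .
\]
For $t>0$ we have $E(t)f_1=K_N(t)(1-\Delta)^Nf_1$. If the assertion failed for some $\varepsilon$ and $N$, then $\langle E(t)f_1,f_2\rangle=o(1/t)$ uniformly in $H$. Since $\int_{H-2}^\infty e^{-t/H}t^{-1}\dd t$ is bounded, $m_\varepsilon(H)$ would tend to zero as $H\to\infty$. We show that it does not.

(ii) The flat solutions. Let $u_i$ be the Dirichlet solution of $(-\Delta-k^2)u_i=f_i$ in $\{z>0\}$. By the mean value property, $u_i$ equals a multiple of the half-space Green function outside $\supp f_i$. The factor converges as $k\to1$ to $\int f\cos(x_1)\dd X>0$. The asymptotics of the Hankel functions give $m_0(H)\to0$ and, uniformly in $x$,
\[
 \partial_zu_i(x,0)=c_*\,H_i\,R_i^{-(n+2)/2}e^{\ii kR_i}\,(1+o(1)),\qquad H_1:=H,\quad H_2:=2H,
\]
with a constant $c_*\ne0$. For $0\le z\le3$, each derivative of $u_i$ is $O(\beta)$, where $\beta(x):=R_1^{-n/2}e^{-R_1/H}$ is bounded in $L^2(\R^n)$ uniformly in $H$.

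(iii) Expansion in $\varepsilon$. Let $\zeta(z)$ be smooth, equal to $1$ for $z\le1$ and to $0$ for $z\ge2$. For small $\varepsilon$ we define on $\Omega_\varepsilon$
\[
 p_i(x,z):=u_i\bigl(x,z-\varepsilon\eta(x)\zeta(z)\bigr)-u_i(x,z),\qquad r_i:=(-\Delta-k^2)p_i .
\]
The function $p_i$ is supported in $z\le2$, and it is $O(\varepsilon\beta)$ together with its derivatives up to order two. Moreover, $u_i+p_i\in H^1_0(\Omega_\varepsilon)$ and $(A-k^2)(u_i+p_i)=f_i+r_i$. By the symmetry of the resolvent and Lemma~\ref{lem:apriori} with $h=1$,
\[
 m_\varepsilon=m_0-\int r_1(u_2+p_2)+\int r_1(A-k^2)^{-1}r_2=m_0-\int_{\Omega_\varepsilon}r_1u_2+O(\varepsilon^2),
\]
uniformly in $H$. By Green's formula, the last integral equals $\int_{\partial\Omega_\varepsilon}(p_1\partial_\nu u_2-u_2\partial_\nu p_1)$, with $\nu$ the outer normal. On the boundary we have $p_1=-\varepsilon\eta\,\partial_zu_1(x,0)+O(\varepsilon^2\beta)$, $u_2=O(\varepsilon\beta)$ and $\partial_\nu u_2=-\partial_zu_2(x,0)+O(\varepsilon\beta)$. Therefore
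\begin{equation}\label{eq:hadamard}
 m_\varepsilon=m_0-\varepsilon\int_{\R^n}\eta\,\partial_zu_1(x,0)\,\partial_zu_2(x,0)\dd x+O(\varepsilon^2).
\end{equation}

(iv) The first order term. By (ii) and the substitution $x=H\xi$, the integral in \eqref{eq:hadamard} equals
\[
 c_*^2\int_{\R^n}\eta(H\xi)\,e^{\ii H\Theta_1(\xi)}G(\xi)\dd\xi+o(1),\qquad
 G(\xi):=\frac{2\,e^{-\Theta_1(\xi)}}{\bigl((1+|\xi|^2)(4+|\xi|^2)\bigr)^{(n+2)/4}},
\]
where $\Theta_1(\xi)=\sqrt{1+|\xi|^2}+\sqrt{4+|\xi|^2}$. Let $H=H^{(j)}\to\infty$. The terms of $\eta$ with index different from $j$ contribute $o(1)$, since $G$ is integrable and $H^{(j+1)}/H^{(j)}\to\infty$. For the $j$th term we use
\[
 \tfrac12(1+\cos\Theta)\,e^{\ii\Theta}=\tfrac14+\tfrac12e^{\ii\Theta}+\tfrac14e^{2\ii\Theta}.
\]
The two oscillating integrals tend to zero, because $\nabla\Theta_1\ne0$ on $\supp\vartheta$. Hence the integral in \eqref{eq:hadamard} converges to $\frac14c_*^2\int\vartheta G\ne0$. It follows that $\liminf_j|m_\varepsilon(H^{(j)})|\ge c\varepsilon-C\varepsilon^2$ with $c>0$, which is positive for small $\varepsilon$.
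\end{proof}

\begin{remark}
The monotonicity condition in Assumption~\ref{ass} is used only in Lemma~\ref{lem:apriori}. The proof of Theorem~\ref{thm:main} therefore applies, with a different $N$, to every open set between two parallel half-spaces for which $\|P_k^{-1}\|$ is bounded by some power of $1+|k|$ in the upper half-plane.
\end{remark}

\end{document}
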